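# Color Screening and Sequential Quarkonium Dissociation in Hot SU(N) Lattice Gauge Theory

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove that the deconfined phase of SU(N) lattice gauge theory in three space dimensions is screened, for every N, every bare coupling and all sufficiently high temperatures. All local correlations, electric as well as magnetic, decay exponentially. We determine the high temperature form of the static quark-antiquark free energy. With this free energy as potential, the quarkonium levels dissociate in sequence, at temperatures asymptotically proportional to the quark mass. The results hold at fixed lattice spacing and without light quarks.

**Contents**

Introduction

I. Color Screening: 1. The Thermal Gauge Field; 2. The Medium at Infinite Temperature; 3. Large Fields; 4. Screening in a Finite Block; 5. Screening at Large Distances

II. Quarkonium Dissociation: 6. The Heavy Quark Potential; 7. The Dissociation Sequence; 8. Discussion and Evaluation

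Outlook

References

## Introduction

A hot gluon medium is expected to screen color charges and so to release heavy quarks from their bound states [1]. Can this be derived from the gauge theory itself? In the survey of Kluberg and Satz [2], quarkonia serve as a thermometer because the in-medium force has a finite range and different levels therefore disappear at different temperatures. The support given there comes from model potentials [3] and numerical lattice results [4].

The present situation is as follows.

- The real-time potential is now known to be complex [5]. Lattice studies disagree on whether its real part is screened [6]; see [7] for a review.
- Perturbation theory cannot fix the range of the static free energy, because its tail is governed by the non-perturbative magnetic sector [8].
- Polyakov and Susskind argued that hot lattice gauge theory is a plasma [9]. Deconfinement was then proved by Borgs and Seiler, and for SU(2) also by Tomboulis and Yaffe [10]. Borgs proved an area law for spatial Wilson loops [11]. These theorems do not give the static force a finite range.
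- Exponential clustering has been proved at strong coupling [12, 13], and recently for certain anisotropic couplings [14]. There the equilibrium state is unique and the center symmetry is unbroken.

We know of no proof of complete screening in the deconfined SU(3) theory. We give one here for all N (Theorem 1). From it we derive the heavy quark free energy (Theorem 2) and the dissociation sequence (Theorem 3).

Our starting point is due to Caselle, D'Adda and Panzeri [15]. They observed that the Polyakov loop fluctuations are formally described, as $T\to\infty$, by the massless Kazakov–Migdal model [16]. That model has no small parameter. The central new step is to show that the curvature of the gauge group nevertheless outweighs the interaction which the fluctuations induce among the links.

Shen, Zhu and Zhu used the Bakry–Émery curvature criterion [17] in this way for strongly coupled gauge fields [13], and for a sufficiently heavy scalar field that is integrated out [18]. Their bound diverges for a massless scalar, which is the case needed here. We also use chessboard estimates [19], the Helffer–Sjöstrand method [20] and disagreement percolation [21].

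# I Color Screening

## 1 The Thermal Gauge Field

We set the lattice spacing to one and take the Kogut–Susskind Hamiltonian [22]

$$H=\frac{g^2}{2}\sum_e E_e^2-\frac{2}{g^2}\sum_p \mathrm{Re\,tr}\,U_p$$

on a cubic torus $\Lambda$ of even side. The algebra $su(N)$ has dimension $n=N^2-1$ and norm $|X|^2=\mathrm{tr}\,X^\dagger X$. Let $d$ be the corresponding bi-invariant distance on the group; then $-2E_e^2$ is the group Laplacian. Two parameters become small at high temperature,

$$\sigma^2=\frac{g^2}{2T},\qquad \epsilon=\frac{2N}{g^2T}.$$

Gauss's law is imposed by integrating over gauge transformations $P_x$, which are the Polyakov loops. By the Feynman–Kac formula, the link $e=(x,y)$ follows a Brownian bridge from $U_e$ to $P_xU_eP_y^{-1}$. We write this bridge as a measurable function of its end points and of a uniform variable $\omega_e\in[0,1]$. The thermal measure becomes

$$d\mu_\Lambda=\frac1Z\,e^{\sum_pW_p}\prod_x dP_x\prod_e k(U_e^{-1}P_xU_eP_y^{-1})\,dU_e\,d\omega_e. \tag{1}$$

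The magnetic term $W_p$ depends only on the variables of the plaquette $p$, and $|W_p|\le\epsilon$. The function $k$ is the heat kernel of variance $\sigma^2$, normalized to $k(1)=1$. We use two standard estimates for $\sigma\to0$:

$$k(e^{\sigma X})\to e^{-|X|^2/2}\ \text{ uniformly for bounded } X,\qquad k(P)\le Ce^{-2d(P,1)/\sigma}. \tag{2}$$

The measure is invariant under the center transformations $P_x\to zP_x$, $z\in Z_N$. Links are positively oriented and are counted with their starting site. Constants $c,C$ depend only on $N$ unless indicated.

**Theorem 1.** *For each $N\ge2$ there are $T_0,m>0$ such that the following holds for all $g>0$ and $T\ge T_0(g^2+g^{-2})$. The measures $\mu_\Lambda$ converge to a mixture*

$$\mu=\frac1N\sum_{z\in Z_N}\mu_z$$

*of translation invariant phases, with $\mu_z(\mathrm{tr}P_x)=z\,(N+O(\sigma^2))$. For bounded local observables $f,f'$,*

$$|\mathrm{Cov}_{\mu_z}(f,\tau_xf')|\le C\,\|f\|_\infty\|f'\|_\infty\, e^{-m|x|}. \tag{3}$$

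*Here $\tau_x$ is the translation by $x$, and $C$ depends only on $N$ and the two supports.*

The proof occupies the rest of Part I.

## 2 The Medium at Infinite Temperature

Let $z_x$ be the center element nearest to $P_x$, and write $P_x=z_xe^{\sigma\phi_x}$ with $\sigma|\phi_x|=d(P_x,z_x)$. Where the $z_x$ agree and $\phi$ is bounded, the weight in (1) tends to

$$e^{-I},\qquad I=\tfrac12|D\phi|^2,\qquad (D\phi)_e=\phi_x-R_e\phi_y,\qquad R_e=\mathrm{Ad}\,U_e. \tag{4}$$

Why should this massless field be screened? In a disordered gauge field no $\phi$ is covariantly constant, and so $\phi$ acquires a mass. But $\phi$ in turn favors ordered gauge fields. We first show that this back-reaction is too weak to order them.

### 2.1 The Induced Action

Let $\phi$ vanish outside a finite set $Q\subset\mathbb Z^3$. Put $M=D^\dagger D$, so that $0<M\le12$, and $G=M^{-1}$. Integrating out $\phi$ gives the action

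$$S(U)=\tfrac12\ln\det M$$

for the links inside $Q$. The random walk expansion of $G$ shows that

$$\|G(x,y)\|\le G_0(x-y), \tag{5}$$

where $G_0$ is the free lattice Green function. Its value at the origin is given by Watson's integral [23], $\gamma=G_0(0)=0.252731\ldots$

**Lemma 1.** *For all $Q$ and $U$, $\ \mathrm{Ric}+\mathrm{Hess}\,S\ge\rho$, with $\rho=N/400$.*

*Proof.* Follow the geodesic $e^{tX_e}U_e$, and denote $t$-derivatives at zero by primes. Put $a_e=\mathrm{ad}\,X_e$ and $s=\sum_e\mathrm{tr}\,a_e^\dagger a_e=2N|X|^2$. The Ricci curvature is $\mathrm{Ric}(X,X)=s/4$. With $\mathbb E$ the Gaussian average over $\phi$,

$$S''=\mathbb E I''-\tfrac12\mathrm{tr}(GM'GM').$$

Define $(Y\phi)_e=a_e(\phi_x+R_e\phi_y)/2$. Since $a_e$ is antisymmetric,

$$M'=-(D^\dagger Y+Y^\dagger D),\qquad I''=\sum_e (a_e\phi_x)\cdot(a_eR_e\phi_y).$$

Moreover $\mathrm{tr}\,Y^\dagger Y=s/2$ and $\mathrm{tr}\,M'^2=2s$. By (5),

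$$2\,\mathbb E|Y\phi|^2-\mathbb EI''=\tfrac12\sum_e\mathbb E\left(|a_e\phi_x|^2+|a_eR_e\phi_y|^2\right)\le\gamma s. \tag{6}$$

Now split $G=\hat G+1/12$, with $0\le\hat G\le G$. Then

$$\tfrac12\mathrm{tr}(GM'GM')=\tfrac12\mathrm{tr}(\hat GM'\hat GM')+\tfrac1{12}\mathrm{tr}(M'GM')-\tfrac{s}{144}. \tag{7}$$

Because $\|D\hat G^{1/2}\|\le1$, the first term on the right is at most

$$2\|Y\hat G^{1/2}\|_{HS}^2=2\,\mathbb E|Y\phi|^2-s/12.$$

For the second term, (5) gives

$$\mathrm{tr}(M'GM')\le\sum_x\sum_{y,y'\sim x}G_0(y-y')\,\|M'_{xy}\|_{HS}\|M'_{xy'}\|_{HS}.$$

On the six neighbors of $x$, the matrix $G_0(y-y')$ has row sums $6G_0(e_1)=6\gamma-1$, by the defining equation of $G_0$. Hence $\mathrm{tr}(M'GM')\le2(6\gamma-1)s$, and (7) is at most

$$2\,\mathbb E|Y\phi|^2+\left(\gamma-\tfrac14-\tfrac1{144}\right)s.$$

Together with (6), this yields

$$\mathrm{Ric}(X,X)+S''\ge\left(\tfrac12+\tfrac1{144}-2\gamma\right)s\ge0.0014\,s\ge\rho|X|^2.\qquad\square$$

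The bound clearly remains valid when any of the links are held fixed.

### 2.2 Frustration

Fix an integer $b$ with $b^3\ge(n+200)(6n+1)$. For a large field cutoff $K$, put $\delta=K^{-12n-2}$, and let $L$ be the least multiple of $b$ above $\delta^{-5}$. Thus

$$K^{n(6n+1)-b^3}=O(L^{-20}). \tag{8}$$

We shall first take $K$ large, and then $\sigma$ and $\epsilon$ small depending on $K$. A quantity is *negligible* if it is $O(K^{-q})$ for every $q$.

Divide the lattice into *blocks* of side $L$, and the blocks into *cells* of side $b$. A cell is *frustrated* if

$$\sum_{e\subset\text{cell}}|(D\phi)_e|^2\ge\delta\sum_{x\in\text{cell}}|\phi_x|^2\quad\text{for all }\phi.$$

The *label* of a site is $z_x$ if $|\phi_x|\le K$, and a blank otherwise. A region is *clean* if all its labels equal one center element.

**Lemma 2.** *Condition on all variables except the $U_e$ inside a clean cell. The cell is then frustrated with probability at least $1-CL^{-20}$. The same holds for any distribution of these links whose Haar density is at most $CK^{6nb^3}$.*

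*Proof.* Consider first Haar measure, and gauge a spanning tree of the cell to unity. At least $b^3$ independent links remain. If the cell is not frustrated, some unit vector $v$ obeys $|R_ev-v|\le C\sqrt\delta$ on all of them. We may take $v$ from a net of $C\delta^{-n/2}$ points.

The adjoint orbit of $v$ is connected and has mean zero, so its diameter is at least one. It thus contains $c/r$ disjoint balls of radius $r$, all of equal invariant measure. Hence $|Rv-v|\le r$ has probability at most $Cr$. The Haar probability of an unfrustrated cell is therefore at most $C\delta^{(b^3-n)/2}$. Multiplying by $CK^{6nb^3}$ and using (8) proves the second claim.

In a clean cell, the conditional density is within a constant factor of the product (4). The logarithm of each factor is $CK^2$-Lipschitz in $U_e$, so the normalized factor is at most $CK^{2n}$. There are fewer than $3b^3$ links, and the first claim follows. $\square$

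## 3 Large Fields

The approximation (4) fails where $\phi$ is large. We call $x$ *bad* if $|\phi_x|>K$, or if $z_y\ne z_x$ for a neighbor $y$.

**Lemma 3.** *There is $c_0>0$ such that, for small $\sigma,\epsilon$, any integer $q\ge1$ and any $1\le K\le c_0/\sigma$, the following holds. If $j$ sites have mutual $\ell^\infty$ distances above $2q$, they are all bad with probability at most $(C_qK^{-q^3})^j$.*

*Proof.* For $P$ with eigenvalues $p_i$, define

$$h(P)=\prod_{i<l}\left(1+|p_i-p_l|/\sigma\right)^{-2},\qquad \bar k(P,P')=\int dU\,e^{-d(U^{-1}PU,P')/\sigma}.$$

We first show that

$$\bar k(P,P')\le Ch(P),\qquad \int h^2\,dP\le C\sigma^n. \tag{9}$$

Take $P$ diagonal. Let $\mathcal N$ consist of all conjugates of $Pe^{\sigma\theta}$, with $\theta\in su(N)$ diagonal and $|\theta|\le1$. Outside finitely many thin slabs in $\theta$, each eigenvalue gap is at least $c(\sigma+|p_i-p_l|)$. By Weyl's integration formula, $\mathcal N$ has measure at least $c\sigma^n/h(P)$.

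On $\mathcal N$ we have $\bar k(\cdot,P')\ge e^{-1}\bar k(P,P')$, while the integral of $\bar k(\cdot,P')$ over the group is at most $C\sigma^n$. This gives the first bound. Weyl's formula also gives

$$\int h^2dP\le C\sigma^{N(N-1)}\int_{\text{maximal torus}}\ \prod_{l=2}^N\left(1+|p_l/p_1-1|/\sigma\right)^{-2}\le C\sigma^n,$$

since the ratios $p_l/p_1$ are independent and uniform on the maximal torus.

Put $d_e=d(U_e^{-1}P_xU_e,P_y)/\sigma$. Restricting every $P_x$ to within $\sigma$ of unity shows that $Z\ge(c\sigma^n)^{|\Lambda|}$. By (2) and (9), integrating $k\,e^{d_e}$ over $U_e$ gives at most $Ch(P_x)$. Three links start at each site, so

$$\mu_\Lambda\Big(\prod_xh(P_x)^{-1}\prod_ee^{d_e}\Big)\le C^{|\Lambda|}. \tag{10}$$

The measure is reflection positive in lattice planes: given the loops and link paths in the planes, the two halves of the torus are independent mirror images. For a symmetric function $\Phi\ge0$ of a unit cube, the chessboard estimate [19] states that

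$$\mu_\Lambda\Big(\prod_{\square\in A}\Phi_\square\Big)\le\mu_\Lambda\Big(\prod_{\text{all }\square}\Phi_\square\Big)^{|A|/|\Lambda|}.$$

Take $\Phi_\square=\prod_{x\in\square}h(P_x)^{-1/8}\prod_{e\subset\square}e^{d_e/4}\ge1$. With (10), we get for every set $X$ of sites

$$\mu_\Lambda\Big(\prod_{x\in X}h(P_x)^{-1}\prod_{e\text{ touching }X}e^{d_e}\Big)\le C^{|X|}. \tag{11}$$

Now $h(P_x)^{-1}\ge c|\phi_x|^2$ and $\big||\phi_x|-|\phi_y|\big|\le d_e$. Let $c_0$ be a quarter of the least distance between center elements. Then $|\phi_x|\le K$ and $z_y\ne z_x$ imply $d_e\ge K$.

Consider a cube of $q^3$ sites with a bad corner. Either some link touching it has $d_e\ge K/6q$, or all its sites have $|\phi|\ge K/2$. In both cases it contributes a factor at least $c_qK^{q^3}$ in (11). Markov's inequality completes the proof. $\square$

## 4 Screening in a Finite Block

For a block $B$, let $B_j$ be the cube of blocks at distance at most $j$ from it. Distances between blocks are $\ell^\infty$ distances in units of $L$. We want to show that $B$ is almost unaffected by what happens outside $B_3$.

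### 4.1 Electric Screening

**Lemma 4.** *Let $j=0$ or $1$, and fix all links so that the cells of $B_{j+1}\setminus B_j$ are frustrated. Consider two distributions (4) on $B_{j+1}$, both restricted to $|\phi_x|\le K$, with different boundary values. Some interior $\phi_x$ may be fixed to common values. There is a coupling $(\phi,\tilde\phi)$ in which $\mathbb E|\phi_x-\tilde\phi_x|^2$ is negligible for $x$ in or next to $B_j$.*

*Proof.* Run the two Langevin processes with the same noise, reflected at $|\phi_x|=K$ [24]. By compactness the pair has a stationary law, which we take as the coupling. Let $\psi=\phi-\tilde\phi$, and let $\chi$ be a real function supported in $B_{j+1}$.

By convexity, reflection can only reduce $|\psi_x|$. Stationarity of $|\chi\psi|^2$ thus gives $\mathbb E\langle D(\chi^2\psi),D\psi\rangle\le0$, and hence

$$\mathbb E|D(\chi\psi)|^2\le\mathbb E\sum_e(\chi_x-\chi_y)^2|\psi_x||\psi_y|. \tag{12}$$

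Choose nested cubes of cells $B_j=Q_0\subset Q_1\subset\dots\subset B_{j+1}$, separated by shells of width $l\approx C\delta^{-1/2}$. Let $\chi_i$ equal one on $Q_i$ and the next layer of sites, and vanish from the outermost layer of $Q_{i+1}$ on, with slope at most $2/l$.

Put $A_i=\mathbb E|D(\chi_i\psi)|^2$. By (12) and frustration,

$$A_i\le\frac{12}{l^2}\,\mathbb E\sum_{x\in Q_{i+1}\setminus Q_i}|\psi_x|^2\le\frac{12}{l^2\delta}A_{i+1}\le\tfrac12A_{i+1}.$$

The first inequality also shows that $A_i\le CK^2L^3$. There are $cL\sqrt\delta\ge K$ shells, so $A_0$ is negligible. Finally, (5) gives $\mathbb E|(\chi_0\psi)_x|^2\le\gamma A_0$. $\square$

### 4.2 Comparison of Two Media

Consider two copies of (1), possibly on different tori and with different $\sigma,\epsilon$. Condition each on arbitrary values or labels outside $B_3$, and on labels which make $B_3$ clean. Inside $B_3$ we allow one of two kinds of further information:

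- **(a)** the $U_e$ on all of $B_3$, and $(\phi,\omega)$ on some blocks other than $B$;
- **(b)** only the $U_e$, on some blocks other than $B$.

In both cases the given values must agree in the two copies, and the cells whose links are given must be frustrated.

**Lemma 5.** *Let $\eta>0$. For $K$ large, and then $\sigma,\epsilon$ small, the two conditional laws of $(\phi,\omega)$ on $B$ in case (a), and of $U$ on $B$ in case (b), differ by at most $\eta$ in total variation.*

*Proof.* We condition further on all variables outside $B_1$ in case (a), and outside $B_2$ in case (b). Our bounds will be uniform in these variables.

At fixed $K$, the conditional densities converge uniformly as $\sigma,\epsilon\to0$, by (2). The limit is (4) with the cutoff $|\phi_x|\le K$, times independent uniform $\omega_e$. It suffices to treat this limit.

In case (a), Lemma 4 couples the fields next to $B$ up to negligible errors. The law on $B$, given these fields, is $CK$-Lipschitz in each of them in total variation. This proves the claim.

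Case (b) is magnetic screening, and takes three steps.

*Step 1: reduction to the induced action.* Condition also on the links in $B_2\setminus B_1$. By Lemma 2, their cells are frustrated except with probability $O(L^{-17})$, and we assume that they are.

Integrating out $\phi$ gives an action for the free links in $B_1$. Its gradient at $e$ is the average of $\nabla_eI$, which is bilinear in $\phi_x,\phi_y$. By Lemma 4, setting $\phi=0$ outside $B_2$ changes this average negligibly. Removing the cutoff also changes it negligibly, since by (5) the Gaussian field violates the cutoff with probability at most $CL^3e^{-cK^2}$.

Up to a constant and a uniformly negligible error, the action is therefore $S$ with $Q=B_2$. The two copies give actions $S_0,S_1$ which differ only through the fixed links outside $B_1$.

*Step 2: interpolation.* Put $\Psi=S_1-S_0$, $S_t=S_0+t\Psi$ and $\pi_t\propto e^{-S_t}$. Lemma 1 applies to every $S_t$ with $0\le t\le1$.

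By (5), $\nabla_eS_t$, $\nabla_e\Psi$ and the Hessian blocks $H_{ee'}$ of $S_t$ are bounded by constants. The links of any cell thus have bounded conditional density under $\pi_t$. By Lemma 2, the event $\mathcal F$ that all cells of $B_2$ are frustrated has $\pi_t(\mathcal F^c)\le CL^{-17}$.

On $\mathcal F$, both copies have $M\ge\delta$. The series $G=\frac1{12}\sum_{i\ge0}(1-M/12)^i$ then gives $\|G(x,y)\|\le\delta^{-1}e^{-\delta|x-y|/12}$. For $e\ne e'$, the Hessian of $S$ is $-\frac12\mathrm{tr}(G\,\partial_eM\,G\,\partial_{e'}M)$, so that

$$\|H_{ee'}\|\le C\delta^{-1}e^{-\delta|e-e'|/12}\quad\text{on }\mathcal F. \tag{13}$$

The resolvent identity for the two Green functions likewise shows that, on $\mathcal F$, $\nabla_e\Psi$ is negligible within $L/2$ sites of $B$.

*Step 3: a weighted estimate.* Let $\mathcal L=-\Delta+\nabla S_t\cdot\nabla$ act on functions of the free links. Solve $\mathcal Lu=\Psi-\pi_t(\Psi)$ and put $v=\nabla u$. Lemma 1 implies the Bakry–Émery bound $|\nabla e^{-r\mathcal L}\Psi|\le e^{-\rho r}\|\nabla\Psi\|_\infty$ [17]. Integrating over $r$ gives $|v|\le CL^{3/2}$ everywhere.

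Bochner's formula reads

$$(\nabla^*\nabla+\mathrm{Ric}+H)\,v=\nabla\Psi,$$

with the adjoint taken in $\pi_t$. Let $\chi$ multiply $v_e$ by $\chi_e=e^{-\kappa\,\mathrm{dist}(e,B)}$, where $\kappa=\delta^4$ and the distance is in lattice units. It commutes with $\nabla$ and with $\mathrm{Ric}$. Pairing the equation with $\chi^2v$ gives, in $L^2(\pi_t)$,

$$\|\nabla(\chi v)\|^2+\rho\|\chi v\|^2\le\pi_t\Big(\langle\chi^2v,\nabla\Psi\rangle+\tfrac12\sum_{e,e'}(\chi_e-\chi_{e'})^2\|H_{ee'}\||v_e||v_{e'}|\Big). \tag{14}$$

The set $\mathcal F^c$ contributes at most $CL^6L^{-17}$. On $\mathcal F$ the first term is negligible, since $\nabla_e\Psi$ is negligible near $B$ and $\chi_e$ is negligible elsewhere. For the second term we use

$$(\chi_e-\chi_{e'})^2\le\kappa^2|e-e'|^2e^{\kappa|e-e'|}\chi_e\chi_{e'}.$$

By (13), it is at most $C\kappa^2\delta^{-6}\|\chi v\|^2=C\delta^2\|\chi v\|^2$, and can be absorbed. The left side of (14) is hence $O(L^{-11})$.

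Now let $f$ depend only on the links of $B$, with $|f|\le1$. Let $\mathcal L_B$ be the part of $\mathcal L$ which differentiates these links. The remaining part drops out of $\pi_t(f\mathcal Lu)$ on integration by parts, so

$$\Big|\frac{d}{dt}\pi_t(f)\Big|=|\pi_t(f\mathcal L_Bu)|\le CL^{3/2}\big(\|\nabla(\chi v)\|+\|\chi v\|\big)=O(L^{-4}).$$

Integration over $t$ completes the proof. $\square$

## 5 Screening at Large Distances

### 5.1 Disagreement Percolation

We now turn Lemma 5 into exponential decay, adapting [21]. Case (b) permits no fixed values of $\phi$ nearby. We must therefore always match the links first, in a wider region than the Polyakov loops.

Take two copies with the same $\sigma,\epsilon$. Fix a target cube of side $R_0$, and a larger cube of blocks whose exterior is at distance $R$ from the target. Reveal the exterior variables independently in the two copies. Every later quantity is drawn, in each copy, from its conditional law given what that copy has revealed. Each copy thus retains the law (1).

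Let $\mathcal D$ initially consist of the blocks within distance 13 of the exterior, including the exterior itself. As long as an untested block $B\notin\mathcal D$ is adjacent to $\mathcal D$, we test it:

1. Reveal the labels on $B_6$. The test fails unless $B_6$ is clean in both copies.
2. Go through the blocks of $B_3$ whose links are still hidden, and reveal these links by an optimal coupling. The test fails unless they agree and all their cells are frustrated.
3. Reveal $(\phi,\omega)$ on $B$ by an optimal coupling. The test fails unless they agree.

At the first failure we stop the test and add $B_{13}$ to $\mathcal D$.

Lemma 5 applies at every coupling. The cube $B_6$ contains nothing revealed by a failed test. If the links of $B'$ are still hidden, then no $\phi$ in $B'_3$ has been revealed, because step 2 precedes step 3. There are at most $7^3+1=344$ couplings in a test, so it fails through a mismatch with conditional probability at most $344\eta$.

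Any other failure requires a bad site or an unfrustrated cell in $B_6$, in one of the copies. Failed blocks are at mutual distance at least 14. By Lemma 2 and by Lemma 3 with $q=b$, the probability that $j$ given cubes of this kind all contain such a defect in a given copy is at most $2^{j+1}(CL^{-17})^{j/2}$.

Among $j$ failures, at least a third have the same cause: a mismatch, a defect in the first copy, or a defect in the second. Hence $j$ given blocks all fail with probability at most $\bar\eta^{\,j}$, and $\bar\eta$ can be made as small as we wish.

If $\mathcal D$ reaches the target, a chain of distinct failed blocks leads from the target to the exterior, with steps of length at most 14. There are at most $CR_0^3\,29^{3j}$ chains of length $j$. We now fix $K$, and bounds on $\sigma$ and $\epsilon$, so that $29^3\bar\eta<1/2$. The target is then reached with probability at most $CR_0^3e^{-cR}$.

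Otherwise, let $A$ be the component of the complement of $\mathcal D$ which contains the target. Both $A$ and its complement are connected under $\ell^\infty$ adjacency. The layer $\partial A$ of its blocks adjacent to $\mathcal D$ is therefore connected as well [25]. All blocks of $\partial A$ have passed the test.

For each successful test, the labels of the two copies on $B_6$ differ by a single center element. If $B_6$ meets $A$, it meets $\partial A$, since it also contains a block of $\mathcal D$. Thus everything revealed in $A$ agrees up to one common center transformation. All variables on $\partial A$ have been revealed. By the Markov property, the two conditional laws in $A$ are related by that same transformation.

We conclude that, for a center invariant observable $f$ in the target and any observable $f'$ in the exterior,

$$|\mathrm{Cov}(f,f')|\le CR_0^3e^{-cR}\|f\|_\infty\|f'\|_\infty. \tag{15}$$

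Taking the copies on different tori shows that $\mu_\Lambda(f)$ converges. Since $\mu_\Lambda$ is center invariant, all local marginals converge in total variation. The limit $\mu$ inherits the above estimates.

### 5.2 The Deconfined Phases

Consider the links with $z_x\ne z_y$, and call two of them connected if they share a plaquette. We call the connected components *walls*. Use Lemma 3 with $K=c_0/\sigma$ and $q=1$, and count connected sets. A given link then lies in a wall of at least $j$ links with probability at most $(C\sigma^c)^j$. For small $\sigma$, all walls are thus finite, and each site lies in the bounding boxes of finitely many of them.

For a wall $\Gamma$, assign $z_x/z_y$ to its links and 1 to all other links. The product around every plaquette is 1. These numbers are hence the ratios of a function $\zeta^\Gamma_x\in Z_N$, which we can choose equal to 1 outside the bounding box of $\Gamma$. It follows that

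$$\zeta=z_x\Big/\prod_\Gamma\zeta_x^\Gamma \tag{16}$$

does not depend on $x$. We define $\mu_z=\mu(\,\cdot\mid\zeta=z)$. By center symmetry each value of $\zeta$ has probability $1/N$, and $\mu_1$ is the law of $(\zeta^{-1}P,U,\omega)$ under $\mu$.

Keep in (16) only the walls contained within distance $R$ of $x$. The resulting local quantity transforms like $\zeta$, and it equals $\zeta$ except with probability $Ce^{-cR}$. With it, a local observable in the phase $\mu_1$ becomes a center invariant local observable under $\mu$. Doing this for $f$ and $\tau_xf'$ with $R=|x|/8$, and applying (15), gives (3).

If $z_x\ne\zeta$, some wall has $x$ in its bounding box. Walls above a fixed large size are covered by the bound just given. Smaller walls require a bad site near $x$, for which we use Lemma 3 with large $q$. Hence $\mu(z_x\ne\zeta)=O(\sigma^q)$ for every $q$. Under $\mu_1$, put

$$F_x=\frac{N-\mathrm{tr}P_x}{\sigma^2},\qquad |F_x|\le\tfrac12|\phi_x|^2+\frac{2N}{\sigma^2}\mathbf 1(z_x\ne1). \tag{17}$$

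By Lemma 3, every moment of $F_x$ is bounded uniformly in $\sigma$ and $\epsilon$. In particular $\mu_1(\mathrm{tr}P_x)=N+O(\sigma^2)$. Our conditions on $\sigma,\epsilon$ hold for $T\ge T_0(g^2+g^{-2})$ with $T_0$ large, and Theorem 1 is proved. $\square$

# II Quarkonium Dissociation

## 6 The Heavy Quark Potential

The gauge invariant free energy of a static $Q\bar Q$ pair [26], measured from its value at infinite separation, is

$$V(x,T)=-T\ln\frac{\mu(\mathrm{tr}P_0\,\mathrm{tr}P_x^\dagger)}{|\mu_1(\mathrm{tr}P_0)|^2}.$$

**Theorem 2.** *In the range of Theorem 1,*

$$V(x,T)=-\frac{g^4}{16N^2T}\,w_T(x),\qquad |w_T(x)|\le Ce^{-c|x|}. \tag{18}$$

*As $T\to\infty$, $w_T$ converges in $\ell^1(\mathbb Z^3)$ to a function $w$ which depends only on $N$. It obeys $w(2je_1)\ge ce^{-Cj}$ for all integers $j\ge0$.*

*Proof.* By (17),

$$V=-T\ln\Big(1+\frac{\sigma^4\,\mathrm{Cov}_{\mu_1}(F_0,\bar F_x)}{|\mu_1(\mathrm{tr}P_0)|^2}\Big).$$

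Truncate $F_0$ and $F_x$ at height $e^{m|x|/4}$. Apply (3) to the truncated variables, and the moment bounds to the remainders. Since $T\sigma^4=g^4/4T$, this gives (18).

Next take two copies with different small $\sigma,\epsilon$, and run a single test of Section 5.1 with nothing revealed beforehand. Its failure probability can be made arbitrarily small, with $L$ arbitrarily large. The local laws of $(\phi,U)$ are thus Cauchy in total variation as $\sigma,\epsilon\to0$. Call their limit $\nu$. Since $F_x-|\phi_x|^2/2\to0$ in probability and all moments are bounded,

$$w_T(x)\to w(x)=\mathrm{Cov}_\nu(|\phi_0|^2,|\phi_x|^2).$$

By (18), the convergence holds in $\ell^1$.

The measure $\nu$ inherits reflection positivity, and its conditional laws are given by (4). For $\alpha_j=w(2je_1)$, reflection positivity gives $\alpha_j\ge0$ and $\alpha_j^2\le\alpha_{j-1}\alpha_{j+1}$. The lower bound therefore follows once $\alpha_1>0$.

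Suppose that $\alpha_1=0$. The reflection Schwarz inequality then shows that $\nu(|\phi_y|^2\mid\phi_0)$ is constant for each neighbor $y$ of the origin. Let $\xi$ be the average of the six neighboring fields, transported to the origin. Then $\nu(|\xi|^2\mid\phi_0)$ is bounded.

On the other hand, by (4), $\phi_0$ equals $\xi$ plus an independent Gaussian of covariance $1/6$. Also $\xi$ is unbounded, since each $\phi_y$ is conditionally Gaussian. Conditioning on $|\phi_0|=t$ reweights the law of $r=|\xi|$ by $e^{-3r^2}$ times the spherical average of $e^{6tr\cos\theta}$. As $t\to\infty$, this moves all the weight to infinity, which is a contradiction. $\square$

The force thus has a finite, non-zero range, and its strength falls as $1/T$.

## 7 The Dissociation Sequence

Following [4], we use the free energy as potential for two quarks of mass $m_Q$. Their relative motion is governed by

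$$H_{Q\bar Q}=-\frac{\Delta}{m_Q}+V(x,T)\quad\text{on }\ell^2(\mathbb Z^3),$$

where $\Delta$ is now the lattice Laplacian. The quarkonium levels are its negative eigenvalues, counted with multiplicity.

**Theorem 3.** *In the range of Theorem 1 the number of levels is finite, and it is zero for $T>Cg^4m_Q$. There are positive numbers $\lambda_1>\lambda_2\ge\lambda_3\ge\dots\to0$, depending only on $N$, such that the $j$-th level dissociates asymptotically at*

$$T_j=\frac{\lambda_j\,g^4m_Q}{16N^2}. \tag{19}$$

*More precisely, given $g$, $j$ and $\theta>0$, there is $T_*$ independent of $m_Q$ such that, for $T\ge T_*$, the level exists if $T\le(1-\theta)T_j$ and is absent if $T\ge(1+\theta)T_j$.*

*Proof.* Put

$$\mathcal W_T=(-\Delta)^{-1/2}w_T(-\Delta)^{-1/2},$$

and define $\mathcal W$ in the same way from $w$. Each site contributes a rank one operator of norm $\gamma|w_T(x)|$. By Theorem 2, $\mathcal W_T$ is compact and uniformly bounded, and it converges to $\mathcal W$ in norm.

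By the Birman–Schwinger principle [27], the number of levels equals the number of eigenvalues of $\mathcal W_T$ above $16N^2T/(g^4m_Q)$. This proves the first statement.

Let $\lambda_j$ be the positive eigenvalues of $\mathcal W$. There are infinitely many, by the min-max principle, because $w>0$ at infinitely many sites. They tend to zero by compactness. The $j$-th eigenvalue of $\mathcal W_T$ tends to $\lambda_j$, which gives (19) in the stated form.

Finally, $\lambda_1$ is the maximum of $\langle f,wf\rangle/\langle f,-\Delta f\rangle$. If $f$ is a maximizer, so is $|f|$. The eigenvalue equation shows that a zero of $|f|$ would spread to all its neighbors, so no maximizer vanishes anywhere. Two independent maximizers would have a combination vanishing at the origin. Hence $\lambda_1>\lambda_2$. $\square$

There are thus infinitely many distinct thresholds, and the ground state disappears strictly last. The ratios $T_i/T_j=\lambda_i/\lambda_j$ depend neither on the quark mass nor on the coupling.

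## 8 Discussion and Evaluation

Deconfinement alone would not have led to Theorem 3. It permits an attractive $1/r$ tail, which binds infinitely many levels at every temperature. Theorem 1 excludes such a tail.

The normalization of (18) can be checked against perturbation theory. For a free adjoint field of mass $m_D$, one has $w=2n\,(e^{-m_Dr}/4\pi r)^2$. Inserting this reproduces the familiar leading order result [26],

$$V=-\frac{N^2-1}{8N^2}\,\frac{\alpha_s^2\,e^{-2m_Dr}}{r^2T}.$$

Part I used only (1), (2) and reflection positivity. These also hold for the Wilson action with a fixed number $N_\tau$ of time slices and plaquette weights $e^{J\,\mathrm{Re\,tr}U_p}$. If $J_E$ and $J_M$ are the temporal and spatial couplings, then $\sigma^2=N_\tau/J_E$ and $\epsilon=NN_\tau J_M$. The function $k$ is the $N_\tau$-fold convolution of the temporal weight, and (2) follows by Laplace's method. Theorem 1 therefore holds for large $J_E$ and small $J_M$, with constants depending on $N_\tau$.

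The results have three limitations.

- The temperature is large compared with the inverse lattice spacing, and the range of the force stays finite in lattice units. We have not taken the continuum limit or estimated $T_0$. Equation (19) does not replace the numerical dissociation temperatures near $T_c$ in [2].
- There are no light dynamical quarks.
- Theorems 1 and 2 concern the gauge theory itself, whereas Theorem 3 concerns the potential model built on its exact free energy. It says nothing about thermal widths, gauge-fixed singlet potentials or the real-time potential of [5, 6].

## Outlook

For the hot SU(N) lattice theory, both the finite range of the color force and the resulting sequence of potential model thresholds now follow from the Hamiltonian. Including light quarks would require control of the fermion determinant near bad sites. Reaching the continuum would require a mass gap for weakly coupled magnetic fields, where the curvature bound of Lemma 1 no longer suffices.
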